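\documentclass[notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{opr}{Definition}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\rk}{rk}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\wh}{\widehat}

\begin{document}

\title{On the stability manifold of a del Pezzo surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
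We prove that the space of Bridgeland stability conditions on any complex del Pezzo surface is connected. In particular, the component found by Li on the projective plane is the only one. Thus every stability condition on $\PP^2$ is geometric or algebraic, and $\Stab(\PP^2)$ is contractible.
\end{abstract}

\section{Introduction}

The stability manifold $\Stab(X)$ of a smooth complex projective variety $X$ is the space of numerical stability conditions on $D^b(X)$ with the support property \cite{Br1}. A stability condition is called geometric if all skyscraper sheaves are stable of the same phase. Deforming known examples gives information about the components which contain them. To exclude other components one has to control a t-structure about which nothing is known in advance.

Okada \cite{Ok} and Macr\`\i\ \cite{Ma} determined the stability manifolds of curves. Fu, Li and Zhao showed that all stability conditions are geometric if the Albanese morphism is finite \cite{FLZ}, and Dell showed that on any surface the geometric ones form a connected set \cite{De}. Del Pezzo surfaces also carry non-geometric stability conditions, which come from exceptional collections \cite{Ma}. Li proved that on $\PP^2$ the geometric and the algebraic stability conditions together form a contractible connected component \cite{Li}. This left open whether there are other components. As far as we know, the question has not been answered for any del Pezzo surface.

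Nordskova recently found varieties with disconnected stability manifold, among them a weak Fano threefold with a full exceptional collection \cite{No}; see also Ouchi and Yoshida \cite{OY}. So connectedness is not a formal matter. We prove it for all del Pezzo surfaces.

\medskip
\textbf{Theorem \ref{main}.} \emph{Let $X$ be a complex del Pezzo surface. Then $\Stab(X)$ is connected.}
\medskip

For $\PP^2$ this completes the description of the stability manifold (Corollary \ref{plane}).

The plan resembles that of Zvonareva's computation of the derived Picard group of the Brauer star algebra \cite{Zv}. There an arbitrary tilting complex is reached by mutations, by a theorem of Aihara \cite{Ai}, and a standard route leads from each intermediate algebra back to the star. Here the theorem of Kuleshov and Orlov on mutations \cite{KO} plays the role of Aihara's theorem, and produces a standard component of $\Stab(X)$. We break an arbitrary stability condition into pieces. If one piece is not generated by an exceptional object, we follow a standard route from it to the geometric stability conditions, attaching one exceptional object at a time.

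The new ingredient is that truncating a skyscraper sheaf produces a semiorthogonal decomposition, along which the stability condition is glued. We prove this by restriction to an anticanonical curve. Such restrictions were used by Kuleshov and Orlov for exceptional objects and by Pirozhkov \cite{Pi} for admissible subcategories; Lemma \ref{types} extends Pirozhkov's use of them from projections to truncations. The idea of studying a stability manifold through the Harder--Narasimhan (HN) filtration of a point is taken from Bayer and Bridgeland \cite{BB}.

\section{Preliminaries}

Let $X$ be a del Pezzo surface, $\omega$ its canonical bundle and $\cD=D^b(X)$. We write $\Hom^k(E,F)=\Hom(E,F[k])$, and $\thick(\dots)$ for the thick subcategory generated by some objects. The letter $\cM$ always denotes an admissible subcategory of $\cD$, and $\mathbb S$ its Serre functor. The group $K(\cM)$ is a direct summand of the lattice $K(X)$. In a semiorthogonal decomposition $\cM=\langle\cB,\cA\rangle$ we have $\Hom^*(\cA,\cB)=0$, and the projection triangle of $E$ is written $E_\cA\to E\to E^\cB$.

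\subsection{Restriction to an anticanonical curve}

Fix a smooth anticanonical curve $i:C\to X$ and put $\partial=Li^*$. We recall the standard facts about the elliptic curve $C$ (see \cite{BK}). Every indecomposable object $Y\in D^b(C)$ is a shift of a semistable sheaf and has a phase $\psi(Y)$. We normalize by $\psi(\cO_x)=0$, so that vector bundles have phases in $(-1,0)$. For any $Y$, the notation $Y\ge p$ means that all indecomposable summands of $Y$ have phase $\ge p$, and similarly for other inequalities. An object $Y$ is stable if and only if $\Hom(Y,Y)=\CC$, and then its class $[Y]=(\rk Y,\deg Y)$ is primitive. Non-isomorphic stable objects of the same phase are orthogonal. If $Y,Y'$ are indecomposable and $\psi(Y')-\psi(Y)\notin\ZZ$, then
\[
\Hom^k(Y,Y')\ne0\iff 0<\psi(Y')+k-\psi(Y)<1 .
\]
Autoequivalences act on phases by increasing homeomorphisms.

The stable objects of a given phase are the objects $G_x=\Theta\cO_x$, $x\in C$, for some autoequivalence $\Theta$. We call $\{G_x\}$ a \emph{family}. For $G=G_x$ we put $T_n=\Theta\cO_C(nx)$. There are non-split triangles $T_{n-1}\to T_n\to G$, the phases $\psi(T_n)\in(\psi(G)-1,\psi(G))$ tend to $\psi(G)$, and $\thick(G,T_n)=D^b(C)$.

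The next lemma is checked on each indecomposable summand of $Y$.

\begin{lem}\label{ell}
\emph{(a)} If $\Hom^{\le0}(Y,G_x)=0$ for all $x$, then $Y>\psi(G_x)$. If $\Hom^{\le0}(G_x,Y)=0$ for all $x$, then $Y<\psi(G_x)$.

\emph{(b)} Let $G,T$ be stable with $\psi(G)-1<\psi(T)<\psi(G)$. If $\Hom^{\le0}(Y,G\oplus T)=0$, then $Y\ge\psi(G)$. If $\Hom^{\le0}(G\oplus T,Y)=0$, then $Y\le\psi(T)$.
\end{lem}

The triangle $F\otimes\omega\to F\to i_*\partial F$ and Serre duality give an exact sequence
\begin{equation}\label{les}
\Hom^{2-k}(F,E)^*\to\Hom^k(E,F)\to\Hom^k(\partial E,\partial F)\to\Hom^{1-k}(F,E)^*.
\end{equation}
Its last map is the transpose of restriction with respect to Serre duality on $C$. Thus $\Hom^*(E,F)=\Hom^*(\partial E,\partial F)$ whenever $\Hom^*(F,E)=0$, and $\partial S$ is stable for every exceptional $S$.

Let $R=R_\cM:D^b(C)\to\cM$ be the right adjoint of $\partial|_\cM$, that is, $i_*$ followed by the right projection to $\cM$. Define $\Phi=\Phi_\cM$ by the triangle $\partial RT\to T\to\Phi T$. By Addington's theorem \cite[Proposition 2.1]{Ad}, $\Phi$ is an autoequivalence of $D^b(C)$. For example, $\Phi_\cD T=T\otimes\partial\omega[2]$. For stable $G$ we put
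\[
\ell_\cM(G)=\psi(\Phi G)-\psi(G).
\]
If $\cM=\langle S\rangle$ with $S$ exceptional, then $\Phi_S$ is the spherical twist in $\partial S$. Hence $0\le\ell_S(G)<1$, and $\ell_S(G)=0$ exactly when $\psi(\partial S)-\psi(G)\in\ZZ$.

\begin{lem}\label{adj}
For $E\in\cM$ and $T,T'\in D^b(C)$ the cone of the unit $E\to R\partial E$ is $\mathbb SE[-1]$, and
\begin{gather}
\Hom^k(E,RT)=\Hom^k(\partial E,T),\qquad \Hom^k(RT,E)=\Hom^{k+1}(\Phi T,\partial E).\label{two}
\end{gather}
There is a triangle
\begin{equation}\label{tri}
\RHom(T,T')\to\RHom(RT,RT')\to\RHom(\Phi T,T')[1].
\end{equation}
If $\cM=\langle\cB,\cA\rangle$, then the projection triangle of $RT$ is $R_\cA T\to RT\to R_\cB\Phi_\cA T$, and $\Phi T\simeq\Phi_\cB\Phi_\cA T$.
\end{lem}

\textbf{Proof.} The first claim is the projection of $E\to i_*\partial E\to E\otimes\omega[1]$ to $\cM$. The unit of $RT$ is split by the counit, so $R\Phi T\simeq\mathbb SRT$. Serre duality now gives (\ref{two}), and (\ref{tri}) follows from the definition of $\Phi$. Clearly $(RT)_\cA=R_\cA T=:A$. By (\ref{les}), $R_\cB\partial A$ is the right projection of $A$ to $\cB$. So applying $R_\cB$ to $\partial A\to T\to\Phi_\cA T$ gives $R_\cB\Phi_\cA T=(RT)^\cB$. The last formula follows from the octahedral axiom.\hfill$\Box$

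\begin{opr}
The subcategory $\cM$ is small if $\cM^\perp\subset\cD$ contains an object of non-zero rank.
\end{opr}

Admissible subcategories of a small subcategory are small.

\begin{lem}\label{gen}
If $\rk E\ne0$, then $\cD=\thick(E,i_*G,i_*T_n)$. If $\cM$ is small, then $\cM=\thick(RG,RT_n)$.
\end{lem}

\textbf{Proof.} The objects $i_*G$ and $i_*T_n$ generate the subcategory of complexes supported on $C$. The quotient by it is the derived category of the smooth affine variety $X\setminus C$. By the theorem of Hopkins and Neeman \cite{Ne} this quotient is generated by any complex with full support. For the second claim take $E\in\cM^\perp$ and project to $\cM$.\hfill$\Box$

\subsection{Gluing and mutations}

Denote by $\Stab(\cM)$ the manifold of stability conditions $\sigma=(Z,\cP)$ on $\cM$ with the support property with respect to $K(\cM)$. We write $\phi^\pm(E)$ for the extreme HN phases of $E$, and $\cH_\theta=\cP(\theta,\theta+1]$. The \emph{truncation of $E$ at $\theta$} is the triangle $A\to E\to B$ with $A\in\cP(>\theta)$ and $B\in\cP(\le\theta)$.

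We call $\sigma$ \emph{generic} if $Z$ takes linearly independent classes to $\mathbb R$-linearly independent numbers. Generic stability conditions are dense. For them the stable factors of a semistable object have proportional classes, so a semistable object of primitive class is stable.

We also use the local description of wall-crossing (\cite[Section 9]{Br2}, \cite[Section 2]{BB}). Given $\sigma_0$ and a class $v$, the following holds for all $\sigma$ close to $\sigma_0$: an object of $\cP_0(\phi)$ of class $v$ is $\sigma$-stable if all its proper non-zero subobjects in $\cP_0(\phi)$ have smaller $\sigma$-phase.

For $\cM=\langle\cB,\cA\rangle$ and stability conditions $\sigma_\cB,\sigma_\cA$ consider the condition
\[
\Hom\big(\cP_\cB(>\theta),\cP_\cA(\le\theta+1)\big)=0.\tag{$*_\theta$}
\]

\begin{thm}\label{CP} \emph{(Collins, Polishchuk, \cite[Lemma 2.1, Theorems 3.6 and 4.3]{CP})}
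Under $(*_\theta)$ the two hearts at $\theta$ generate by extensions the heart of a bounded t-structure on $\cM$, for which both projections are exact. If also $(*_{\theta'})$ holds for some $\theta<\theta'<\theta+1$, this heart and the sum of the central charges define a stability condition. For fixed $\theta,\theta'$ it depends continuously on $(\sigma_\cB,\sigma_\cA)$.
\end{thm}

We say that this stability condition is \emph{glued}. Its heart at $\theta'$ has the same description. So for a semistable object, the HN phases of both projections lie in a single integer translate of $(\theta,\theta']$ or of $(\theta',\theta+1]$. This gives the support property. The two hearts are Serre subcategories of the glued heart, so stable objects of $\cA$ and $\cB$ remain stable.

Raising all phases of $\sigma_\cA$ preserves $(*_\theta)$. By (\ref{two}) and Lemma \ref{ell}(b) there is a constant $c$, locally uniform in $(\sigma_\cB,\sigma_\cA)$, such that $\partial\cP_\cB(\ge\theta)\ge\theta-c$ and $\partial\cP_\cA(\le\theta)\le\theta+c$. By (\ref{les}), all conditions $(*_\theta)$ therefore hold once $\sigma_\cA$ is raised enough. Consequently, for connected components $\Sigma_\cB\subset\Stab(\cB)$ and $\Sigma_\cA\subset\Stab(\cA)$, all stability conditions glued from them lie in one component
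\[
\Sigma_\cB*\Sigma_\cA\subset\Stab(\cM).
\]
Comparing hearts and central charges shows that $*$ is associative. A component is \emph{decomposable} if it has this form with $\cA,\cB\ne0$. For exceptional $S$ put $\Sigma_S=\Stab(\langle S\rangle)\simeq\CC$.

\begin{lem}\label{eta}
Let $S$ be exceptional.

\emph{(a)} Let $\cM=\langle\cB,S\rangle$ and $\Hom(\cP_\cB(\ge\phi),S)=0$. There is $\eta>0$ such that $(*_\theta)$ holds whenever $\theta>\phi-\eta$ and $S$ is given a phase $>\theta$.

\emph{(b)} Let $\cM=\langle S,\cA\rangle$ and $\Hom(S,\cP_\cA(\le\phi))=0$. There is $\eta>0$ such that $(*_{\theta-1})$ holds whenever $\theta<\phi+\eta$ and $S$ is given a phase $\le\theta$.
\end{lem}

\textbf{Proof.} In (a) the right projection of $S$ to $\cB$ lies in $\cP_\cB(<\phi)$, hence in $\cP_\cB(\le\phi-\eta)$ for some $\eta>0$. Only the shifts $S[k]$ with $k\le0$ have phase $\le\theta+1$. Part (b) is dual.\hfill$\Box$

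\begin{thm}\label{KO} \emph{(Kuleshov, Orlov, \cite{KO})}
An exceptional object of $\cD$ is a shift of a vector bundle or of a line bundle on a $(-1)$-curve. For an exceptional pair $(E,F)$ the space $\Hom^*(E,F)$ is concentrated in at most one degree. Any two full exceptional collections are related by mutations and shifts.
\end{thm}

Thus an exceptional pair generates the derived category of a generalized Kronecker quiver, and a mutation of the pair is realized by a tilt at a simple object. So $\Sigma_E*\Sigma_F$ does not change under mutation (see \cite[Section 3]{Ma}).

\section{Truncations and the stability manifold}

\begin{opr}
A cut of $T\in D^b(C)$ in $\cM$ is a triangle $A\to RT\to B$ in $\cM$ with $\Hom^{\le0}(A,B)=0$. We denote by $\wh T$ the cone of the adjoint morphism $\partial A\to T$.
\end{opr}

Every truncation of $RT$ is a cut. If $A$ is the first HN factor of $RT$ we speak of the \emph{top cut}, and if $B$ is the last one, of the \emph{bottom cut}.

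\begin{lem}\label{key}
Let $(A,B)$ and $(A',B')$ be cuts of $T$ and $T'$ such that $\Hom^{\le0}(A,B')=\Hom^{\le0}(A',B)=0$. There is a long exact sequence
\[
0\to\Hom^1(\wh T,\wh T')\to\Hom^1(T,T')\xrightarrow{\delta}\Hom^1(A,B')\to\Hom^2(\wh T,\wh T')\to\Hom^2(T,T')\to\cdots,
\]
where $\delta(f)$ is the composite of $Rf$ with $A\to RT$ and $RT'[1]\to B'[1]$.
\end{lem}

\textbf{Proof.} In a dg enhancement, $\RHom(\wh T,\wh T')$ is the total complex of
\[
\RHom(T,\partial A')\to\RHom(T,T')\oplus\RHom(\partial A,\partial A')\to\RHom(\partial A,T').
\]
It receives a map from the total complex $N$ of
\[
\RHom(T,T')\oplus\RHom(A,A')\to\RHom(\partial A,T')=\RHom(A,RT'),
\]
and there is a triangle $N\to\RHom(T,T')\to\RHom(A,B')$. So it is enough to show that $Q=\Cone(N\to\RHom(\wh T,\wh T'))$ has no cohomology in degrees $\ge0$.

The complex $Q$ is the cone of
\[
u:\RHom(T,\partial A')\to\Cone\big(\RHom(A,A')\to\RHom(\partial A,\partial A')\big).
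\]
By Serre duality on $C$ and (\ref{les}), $H^k(u)$ is, up to sign, the transpose of
\[
\Hom^{1-k}(A',A)\to\Hom^{1-k}(\partial A',T)=\Hom^{1-k}(A',RT).
\]
As $\Hom^{\le0}(A',B)=0$, this map is bijective for $k\ge1$ and injective for $k=0$. Hence $H^{\ge0}(Q)=0$.\hfill$\Box$

\begin{lem}\label{types}
A cut $(A,B)$ of a stable object $G$ is of one of two types.

\emph{Type I:} $\wh G$ is stable and $\Hom^*(A,B)=0$.

\emph{Type II:} $\wh G=0$, the object $A$ is exceptional, and $B\simeq\mathbb SA[-1]$.
\end{lem}

\textbf{Proof.} Apply Lemma \ref{key} with $T=T'=G$. By Serre duality, $\dim\Hom(\wh G,\wh G)=\dim\Hom^1(\wh G,\wh G)\le1$. If $\wh G\ne0$, then it is stable, $\delta=0$ and $\Hom^{\ge2}(\wh G,\wh G)=0$. The sequence gives $\Hom^{\ge1}(A,B)=0$.

If $\wh G=0$, then $A\to RG$ is the unit of $A$, so $B\simeq\mathbb SA[-1]$. Now $\Hom^{\le0}(A,B)=0$ means that $\Hom^{\ge1}(A,A)=0$. For $k\le0$ we have $\Hom^k(A,A)=\Hom^k(A,RG)=\Hom^k(G,G)$.\hfill$\Box$

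\begin{lem}\label{mass}
Let $Y$ be a smooth projective curve of genus $\le1$, let $\Lambda:D^b(Y)\to\cM$ be an exact functor and $\sigma\in\Stab(\cM)$. Let $A\to\Lambda\cO_x\to B$ be a truncation with $\Hom^1(A,B)=0$. If $A$ is the first HN factor, then $\phi^+(\Lambda\cO_y)\ge\phi^+(\Lambda\cO_x)$ for all $y\in Y$. If $B$ is the last one, then $\phi^-(\Lambda\cO_y)\le\phi^-(\Lambda\cO_x)$ for all $y\in Y$. In both cases $\Lambda\cO_y\ne0$.
\end{lem}

\textbf{Proof.} Suppose that the first claim fails for $y$. Choose $\theta$ slightly less than the phase of $A$, so that $B$ and $\Lambda\cO_y$ lie in $\cP(\le\theta)$. Put
\[
\mu(E)=\sum_{k\le0}{\rm Im}\big(e^{-\pi\theta\sqrt{-1}}Z(H^kE)\big),
\]
with cohomology taken in $\cH_\theta$. This function is non-negative, additive on direct sums and subadditive on triangles, and $\mu(\Lambda\cO_y)=0$. Since $\Hom^1(A,B)=0$, the first HN factor of $\Lambda\cO_{nx}$ is an $n$-fold self-extension of $A$. So $\mu(\Lambda\cO_{nx})=n\mu(A)\to\infty$.

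On the other hand, $\cO_Y(nx)\simeq\cO_Y((n-1)y+z)$ for some point $z$. Hence
\[
\mu(\Lambda\cO_{nx})\le\mu(\Lambda\cO_Y[1])+\mu(\Lambda\cO_Y)+\mu(\Lambda\cO_z).
\]
The last term is bounded independently of $z$. Indeed, $\cO_z$ is a direct summand of the Koszul complex of two sections of a fixed very ample line bundle. This is a contradiction. For the second claim sum over $k\ge1$, with $\theta$ slightly greater than the phase of $B$.\hfill$\Box$

\subsection{The standard component}

By Theorem \ref{KO} the component
\[
\Sigma_0=\Sigma_{E_1}*\dots*\Sigma_{E_m}\subset\Stab(X)
\]
is the same for all full exceptional collections $(E_1,\dots,E_m)$. We call it the standard component.

\begin{lem}\label{geo}
Every geometric stability condition lies in $\Sigma_0$.
\end{lem}

\textbf{Proof.} The geometric stability conditions on a surface form a connected set \cite{De}, so it is enough to find one in $\Sigma_0$. If $X$ is a blow-up of $\PP^2$ with exceptional curves $\Gamma_1,\dots,\Gamma_r$, $r\ge0$, and line class $h$, take the collection $\cO,\cO(\Gamma_1),\dots,\cO(\Gamma_r),\cO(h),\cO(2h)$. On $\PP^1\times\PP^1$ take $\cO,\cO(1,0),\cO(0,1),\cO(1,1)$. This is a full strong exceptional collection $L_1,\dots,L_m$, and every $L_m\otimes L_j^{-1}$ is globally generated.

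The simple modules over ${\rm End}(\bigoplus L_j)$ form the dual exceptional collection, so the stability conditions with this module category as heart lie in $\Sigma_0$. Each $\cO_x$ corresponds to a module of dimension vector $(1,\dots,1)$ whose top is the $m$-th simple module. Give the other simple modules a common phase and this one a larger phase. Then all $\cO_x$ are stable.\hfill$\Box$

\begin{lem}\label{onC}
Let $\sigma\in\Stab(X)$ be generic. If the sheaves $\cO_y$, $y\in C$, are semistable of the same phase, then $\sigma$ is geometric.
\end{lem}

\textbf{Proof.} The class of a point is primitive, so these sheaves are stable, say of phase $0$. Apply (\ref{two}) and Lemma \ref{ell}(a) to the stable objects other than the $\cO_y$, and note that $\partial\cO_y=\cO_y\oplus\cO_y[1]$. We get
\[
\partial\cP(>0)>0,\quad\partial\cP(\ge0)\ge0,\quad\partial\cP(\le0)\le1,\quad\partial\cP(<0)<1.
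\]
Let $x\notin C$. Some rational curve passes through $x$, and it meets $C$. Lemma \ref{mass}, applied to its normalization, gives $\phi^-(\cO_x)\le0\le\phi^+(\cO_x)$.

If $\cO_x$ is not semistable, we get a triangle $A\to\cO_x\to B$ with $A,B\ne0$, where either $A\in\cP(>0)$ and $B\in\cP(\le0)$, or $A\in\cP(\ge0)$ and $B\in\cP(<0)$. Since $\partial B\simeq\partial A[1]$, the inequalities force $\partial A=\partial B=0$. As $C$ is ample, $A$ and $B$ have finite support. Any two non-zero sheaves of finite length at the same point admit a non-zero morphism. So $\Hom^{\le0}(A,B)=0$ implies that, at each point, all cohomology sheaves of $A$ lie in lower degrees than those of $B$. Then the connecting maps in cohomology vanish and the triangle is a short exact sequence of non-zero sheaves, which is impossible. Thus $\cO_x$ is semistable of phase $0$, and hence stable.\hfill$\Box$

\subsection{Main result}

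The theorem is deduced from four propositions, which are proved in sections \ref{sI}--\ref{sback}. A point $x\in C$ is \emph{very general} if no curve in $X$ meets $C$ only at $x$. Such points exist because ${\rm Pic}(X)$ is countable.

\begin{prop}\label{pI}
Let $\sigma\in\Stab(\cM)$, and let the truncation $(A,B)$ of $RG$ at $\theta$ be a cut of type I with $A,B\ne0$. Assume that $\cM$ is small, or that $\cM=\cD$ and $G=\cO_x$ with $x$ very general. Then the component of $\sigma$ is $\Sigma_\cB*\Sigma_\cA$ with $\cA,\cB$ non-zero and small.
\end{prop}

\begin{prop}\label{pII}
Let $\sigma\in\Stab(\cM)$ be generic. If the top cut $(A,B)$ of $G$ is of type II, then the component of $\sigma$ has the form $\Sigma'*\Sigma_A$. If the bottom cut $(A,B)$ is of type II, it has the form $\Sigma_B*\Sigma'$.
\end{prop}

\begin{prop}\label{pind}
Let $\cM\ne0$ be small and not generated by one exceptional object. Let $\Sigma\subset\Stab(\cM)$ be an indecomposable component. Then $\ell_\cM(G)\ge1$ for every stable $G$. If $\ell_\cM(G_x)<2$, then for generic $\sigma\in\Sigma$ the objects $RG_x$ are stable of the same phase.
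\end{prop}

We call a component \emph{adapted} to the family $\{G_x\}$ if it contains a stability condition for which all $RG_x$ are stable of the same phase.

\begin{prop}\label{pback}
Let $S$ be exceptional.

\emph{(a)} Let $\cM=\langle\cB,S\rangle$, $\ell_S(G_x)>0$ and $\ell_\cB(\Phi_SG_x)\ge1$. If $\Sigma_\cB$ is adapted to $\{\Phi_SG_x\}$, then $\Sigma_\cB*\Sigma_S$ is adapted to $\{G_x\}$.

\emph{(b)} Let $\cM=\langle S,\cA\rangle$, $\ell_\cA(G_x)\ge1$ and $\ell_S(\Phi_\cA G_x)>0$. If $\Sigma_\cA$ is adapted to $\{G_x\}$, then so is $\Sigma_S*\Sigma_\cA$.
\end{prop}

\begin{thm}\label{main}
$\Stab(X)=\Sigma_0$. In particular, $\Stab(X)$ is connected.
\end{thm}

\textbf{Proof.} We use induction on the Picard rank of $X$. Let $\Sigma$ be a component of $\Stab(X)$.

\emph{1st step: If $\Sigma=\Sigma'*\Sigma_S$ or $\Sigma=\Sigma_S*\Sigma'$ with $\rk S=0$, then $\Sigma=\Sigma_0$.}

By Theorem \ref{KO}, $S$ is a shift of a line bundle on a $(-1)$-curve. Contracting the curve gives a del Pezzo surface $X'$, and both orthogonals of $S$ are equivalent to $D^b(X')$ by Orlov's formula \cite{Or}. By induction $\Sigma'$ is glued from exceptional objects, hence so is $\Sigma$.

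\emph{2nd step: Either $\Sigma=\Sigma_0$, or $\Sigma=\Sigma_1*\dots*\Sigma_m$, where $\cD=\langle\cM_1,\dots,\cM_m\rangle$, the $\cM_j$ are non-zero and small, and the $\Sigma_j$ are indecomposable.}

Take a generic $\sigma\in\Sigma$. Suppose that the top or bottom cut of some $\cO_x$, $x\in C$, is of type II. Then $\partial A\simeq\cO_x$, so $A$ and $B$ have rank $0$. Proposition \ref{pII} and the 1st step give $\Sigma=\Sigma_0$.

Otherwise, by Lemma \ref{mass}, $\phi^+(\cO_x)$ and $\phi^-(\cO_x)$ do not depend on $x\in C$. If they are equal, then $\Sigma=\Sigma_0$ by Lemmas \ref{onC} and \ref{geo}. If not, apply Proposition \ref{pI} to the top cut at a very general point, and keep decomposing the factors. The process stops, since a non-zero category with a stability condition has non-zero Grothendieck group.

\emph{3rd step: All $\cM_j$ but at most one are generated by an exceptional object.}

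For stable $G$ put $G^m=G$ and $G^{j-1}=\Phi_{\cM_j}G^j$. By Lemma \ref{adj},
\begin{equation}\label{sum}
\ell_{\cM_1}(G^1)+\dots+\ell_{\cM_m}(G^m)=\ell_\cD(G).
\end{equation}
If $G$ is a line bundle, then $\ell_\cD(G)<2$ because $\deg\partial\omega<0$. All terms on the left are non-negative, and by Proposition \ref{pind} each non-exceptional factor contributes at least $1$. This proves the claim. If there is no such factor, then $\Sigma=\Sigma_0$.

\emph{4th step: If $\cM_j=\langle S_j\rangle$ for all $j\ne p$ and $\cM_p$ is not of this form, then $\Sigma=\Sigma_0$.}

Now take $G=\cO_x$, so that $G^0=\cO_x[2]$ and the sum (\ref{sum}) equals $2$. Suppose that $\ell_{S_j}(G^j)=0$ for some $j\ne p$. Then $\psi(\partial S_j)\equiv\psi(G^j)=\psi(G^{j-1})$ modulo $\ZZ$. Mutate $S_j$ to the right end of the decomposition if $j>p$, and to the left end if $j<p$. It passes only exceptional objects, so $\Sigma$ does not change. By (\ref{les}), left mutation through $S_k$ acts on restrictions as $\Phi_{S_k}$. Hence the resulting object $S$ has $\psi(\partial S)\equiv\psi(G^m)$ or $\psi(\partial S)\equiv\psi(G^0)$. So $\rk S=0$, and the 1st step applies.

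Otherwise $\ell_{S_j}(G^j)>0$ for all $j\ne p$. Since $m\ge2$, we get $1\le\ell_{\cM_p}(G^p)<2$. By Proposition \ref{pind}, $\Sigma_p$ is adapted to the family of the objects $G^p$. Attach $S_{p+1},\dots,S_m$ and then $S_{p-1},\dots,S_1$, one at a time, using Proposition \ref{pback}. We find that $\Sigma$ is adapted to $\{\cO_x\}_{x\in C}$. These sheaves stay stable under a small deformation to a generic stability condition, so $\Sigma=\Sigma_0$ by Lemmas \ref{onC} and \ref{geo}.\hfill$\Box$

\subsection{Cuts of type I}\label{sI}

Here we prove Proposition \ref{pI}. Let $(A_n,B_n)$ be the truncation of $RT_n$ at $\theta$; if $\cM=\cD$ we take $T_n=\cO_C(nx)$. Cohomology is taken in $\cH_\theta$.

\emph{Claim 1: For $n\gg0$ the connecting map $H^0(RG)\to H^1(RT_{n-1})$ is zero.}

\emph{Proof.} Put $Q_n=\Cone(T_0\to T_n)$, an $n$-fold self-extension of $G$. Since $\Hom^1(A,B)=0$, the truncations of $RQ_n$ are self-extensions of $A$ and $B$, and
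\[
H^0(RQ_{n-1})\to H^0(RQ_n)\to H^0(RG)\to0
\]
is exact. Let $I_n$ be the image of $H^0(RQ_n)\to H^1(RT_0)$. Then $I_{n-1}\subset I_n$, and $I_n/I_{n-1}$ is a quotient of $H^0(RG)$. So its HN phases lie in $[\phi^-(A),\theta+1]$.

Fix $\theta<\theta'<\phi^-(A)$ with $\theta'<\theta+1$. By the support property, ${\rm Im}(e^{-\pi\theta'\sqrt{-1}}Z(I_n))$ grows by at least a fixed positive amount at each strict inclusion. It is bounded by its value on the part of $H^1(RT_0)$ of phases $>\theta'$. Hence $I_{n-1}=I_n$ for $n\gg0$. For such $n$ the kernel of $H^0(RQ_n)\to H^1(RT_0)$ maps onto $H^0(RG)$. This kernel is the image of $H^0(RT_n)$, so $H^0(RT_n)\to H^0(RG)$ is surjective.\hfill$\Box$

\emph{Claim 2: For $n\gg0$ the object $\wh T_n$ is stable, $\psi(\wh G)-1<\psi(\wh T_n)<\psi(\wh G)$, and $\Hom^*(A\oplus A_n,B\oplus B_n)=0$.}

\emph{Proof.} We have $\Hom^1(A,B_n)=\Hom(H^0RG,H^1RT_n)$. So Claim 1 says that the map $\delta$ of Lemma \ref{key} for the pair $(G,T_n)$ vanishes, and $\Hom^1(\wh G,\wh T_n)=\CC$. In particular the cut of $T_n$ is of type I.

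Claim 1 also gives $[\wh T_{n+1}]=[\wh T_n]+[\wh G]$. As these classes are primitive for all large $n$, they are not proportional to $[\wh G]$. Together with $\Hom^1(\wh G,\wh T_n)\ne0$ this gives the inequalities for the phases. It follows that $\Hom^{\ge2}$ vanishes between $\wh G$ and $\wh T_n$ in both directions. Also $\Hom^{\ge2}(G,T_n)=0$ and $\Hom^{\ge1}(T_n,G)=0$. Lemma \ref{key} for $(G,T_n)$ and $(T_n,G)$ now gives $\Hom^*(A,B_n)=\Hom^*(A_n,B)=0$.\hfill$\Box$

Fix such an $n$ and put $\cA=\thick(A,A_n)$, $\cB=\thick(B,B_n)$.

\emph{Claim 3: $\cM=\langle\cB,\cA\rangle$, and $\cA,\cB$ are small.}

\emph{Proof.} The extensions of objects of $\cB$ by objects of $\cA$ form a thick subcategory containing $RG$ and $RT_n$. If $\cM$ is small, Lemma \ref{gen} finishes the proof.

Let $\cM=\cD$. It is enough to show that $A$ or $A_n$ has non-zero rank. Then so does $B$ or $B_n$, Lemma \ref{gen} applies, and $\cA^\perp=\cB$, $\cB^\perp=\cA\otimes\omega$. Suppose that $\rk A=0$. Then $\wh G\simeq\cO_{x'}[k]$ for some $x'$ and $k$. If $k$ is odd, then $\rk\wh T_n<0$ by Claim 2, and $\rk A_n=1-\rk\wh T_n\ne0$.

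Let $k$ be even. Then $c_1(A)\cdot C=0$ and $-c_1(A)^2=\chi(A,A)=\chi(A,\cO_x)=0$. By the Hodge index theorem $c_1(A)=0$. So $\det\partial A=\cO_C(x-x')$ is trivial and $x'=x$. The supports of $A$ and $B$ thus meet $C$ at most in $x$. As $x$ is very general, they are finite. Both contain $x$, because $\Hom^*(A,\cO_x)=\Hom^*(A,A)\ne0$ and $\Hom^*(\cO_x,B)=\Hom^*(B,B)\ne0$. This contradicts $\Hom^*(A,B)=0$.\hfill$\Box$

\emph{Claim 4: $\sigma$ is glued from stability conditions on $\cB$ and $\cA$.}

\emph{Proof.} By Lemma \ref{adj}, $A=R_\cA G$, $\wh G=\Phi_\cA G$ and $B=R_\cB\wh G$, and likewise for $T_n$. If $E\in\cP(>\theta)$, then $\Hom^{\le0}(E^\cB,B\oplus B_n)=0$. So $\partial E^\cB\ge\psi(\wh G)$ by (\ref{two}) and Lemma \ref{ell}(b). If $F\in\cP(\le\theta)$, then $\Hom^{\le0}(A\oplus A_n,F_\cA)=0$, and in the same way $\partial F_\cA[1]\le\psi(\wh T_n)<\psi(\wh G)$. By (\ref{les}),
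\begin{equation}\label{van}
\Hom^{\le1}(E^\cB,F_\cA)=0\qquad\text{for }E\in\cP(>\theta),\ F\in\cP(\le\theta).
\end{equation}

Let $E\to N\to F$ be the truncation at $\theta$ of an object $N\in\cA$. Then $F^\cB\simeq E^\cB[1]$, so by (\ref{van}) the projection triangle of $F$ splits. Hence $F^\cB\in\cP(\le\theta)$ and $\Hom(F,F^\cB)=\Hom(N,F^\cB)=0$, so $F^\cB=0$. If $N\in\cB$, then $E_\cA\simeq F_\cA[-1]$ and the projection triangle of $E$ splits. Hence $\Hom(E_\cA,E)=\Hom(E_\cA,N)=0$, so $E_\cA=0$.

Thus the t-structure restricts to $\cA$ and $\cB$, and (\ref{van}) is condition $(*_\theta)$ for the restrictions. The glued heart is contained in $\cH_\theta$, hence equal to it. So $\cH_\theta\cap\cA$ and $\cH_\theta\cap\cB$ are Serre subcategories, and $\sigma$ restricts to $\cA$ and $\cB$. The truncations of $RG$ and $RT_n$ do not change if $\theta$ is slightly increased, so (\ref{van}) holds for a second value $\theta'$.\hfill$\Box$

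This finishes the proof of Proposition \ref{pI}.

\subsection{Cuts of type II}\label{sII}

We prove Proposition \ref{pII}. An exceptional object has primitive class, so it is stable as soon as it is semistable. In both cases $B\simeq\mathbb SA[-1]$, so that
\begin{equation}\label{dual}
\Hom^k(A,E)=\Hom^{1-k}(E,B)^*\qquad(E\in\cM).
\end{equation}

\textbf{Case 1:} the top cut. Here $A$ is stable of some phase $\phi$. Let $\theta$ be slightly less than $\phi$. By (\ref{dual}), $\Hom^{\ge1}(A,\cP(>\theta))=0$, and also $\Hom^{\le0}(A,\cP(\le\theta))=0$. So $\RHom(A,-)$ is t-exact for $\cH_\theta$. Its kernel $\cB=A^\perp\cap\cM$ is therefore closed under truncation and meets $\cH_\theta$ in a Serre subcategory. Hence $\sigma$ restricts to $\cB$.

A non-zero morphism from $\cP_\cB(\phi)$ to $A$ would be surjective and would force $A\in\cB$. So $\Hom(\cP_\cB(\ge\phi),A)=0$. By Lemma \ref{eta}(a) we can glue the restrictions of $\sigma$, using two angles slightly less than $\phi$. The result has the same heart and central charge as $\sigma$.

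\textbf{Case 2:} the bottom cut. Here $B$ is exceptional and stable of some phase $\phi$. For $\theta$ slightly greater than $\phi$, (\ref{dual}) shows that $\RHom(-,B)$ is exact on $\cH_{\theta-1}$. So $\sigma$ restricts to $\cA={}^\perp B\cap\cM$, and $\Hom(B,\cP_\cA(\le\phi))=0$. We conclude by Lemma \ref{eta}(b).\hfill$\Box$

\subsection{Indecomposable components}\label{sind}

We prove Proposition \ref{pind}. Fix a generic $\sigma\in\Sigma$ and a family $\{G_x\}$. Put $M_x=RG_x$ and $\ell=\ell_\cM(G_x)$.

\emph{Claim 1: The objects $M_x$ are non-zero and semistable of the same phase $\phi$.}

\emph{Proof.} If all $M_x$ vanish, then $\partial\cM=0$ by Lemma \ref{ell}(a). Then $R=0$, which contradicts Lemma \ref{gen}. By Proposition \ref{pII} all top and bottom cuts are of type I. By Lemma \ref{mass} all $M_x$ are non-zero and $\phi^\pm(M_x)$ do not depend on $x$. By Proposition \ref{pI} the top cut has $B=0$.\hfill$\Box$

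\emph{Claim 2: $\ell\ge1$.}

\emph{Proof.} Let $G=G_x$. We have $\Hom^{<0}(M_x,M_y)=0$, and $\Hom(G,G_y)\to\Hom(M_x,M_y)$ is injective. So (\ref{tri}) gives $\Hom^{\le0}(\Phi G,G_y)=0$ for all $y$, that is, $\ell>0$.

Suppose that $\ell<1$, and let $n\gg0$. For $U,V\in\{G,T_n\}$ we have $0<\psi(\Phi U)-\psi(V)<1$. So by (\ref{tri}), $\Hom^*(RU,RV)$ is concentrated in degrees $0$ and $1$, and $\chi(RG,RG)=-\chi(\Phi G,G)>0$. Since $[RT_n]=[RT_0]+n[RG]$, both $\chi(RG,RT_n)$ and $\chi(RT_n,RG)$ are positive. So there are non-zero morphisms in both directions between $RG$ and $RT_n$. By Claim 1, applied also to the family of $T_n$, both objects lie in $\cP(\phi)$.

They generate $\cM$ by Lemma \ref{gen}, so all HN phases in $\cM$ lie in $\phi+\ZZ$. As $\sigma$ is generic, $K(\cM)$ has rank one, and the finite length heart $\cP(\phi)$ has a single simple object $F$. Let $k$ be maximal with $\Hom^k(F,F)\ne0$. Then $\Hom^k$ is right exact in both variables on $\cP(\phi)$, so $\Hom^k(RG,RG)\ne0$ and $k\le1$. Since $\chi(F,F)>0$, the object $F$ is exceptional. It generates $\cM$, contrary to the assumption.\hfill$\Box$

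\emph{Claim 3: If $\ell<2$, then $M=M_x$ is stable.}

\emph{Proof.} Let $\ell=1$. Then $[\partial M]=2[G]$ and $\chi(M,M)=0$. For a class $v\in K(X)$ whose restriction to $C$ has rank $r$ and degree $d$, the Riemann--Roch formula gives
\[
\chi(v,v)=r^2+(r-1)c_1^2-2rc_2\equiv r+(r+1)d\pmod 2.
\]
If $[M]=av$, then $\chi(v,v)=0$, so $r$ and $d$ are even. As $[G]$ is primitive, $a=\pm1$. Thus $[M]$ is primitive and $M$ is stable.

Let $1<\ell<2$. By (\ref{tri}), $\Hom(M,M)=\CC$ and $\chi(M,M)<0$. Let $F$ be a simple subobject of $M$ in $\cP(\phi)$, let $A\subset M$ be the largest subobject with all factors isomorphic to $F$, and put $B=M/A$. Then $\Hom^{\le0}(A,B)=0$, so we have a cut, and $[A]=c[M]$ with $0<c\le1$. Since $\chi(A,A)<0$, the cut is of type I. Hence $0=\chi(A,B)=c(1-c)\chi(M,M)$ and $A=M$. So $F$ is both a quotient and a subobject of $M$, and $\Hom(M,M)=\CC$ gives $M=F$.\hfill$\Box$

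\subsection{Attaching an exceptional object}\label{sback}

We prove Proposition \ref{pback}. Put $N_x=R_\cM G_x$. In both cases $\ell_\cM(G_x)>1$, so $\Hom(N_x,N_x)$ has dimension at most one by (\ref{tri}).

\textbf{Case (a).} Put $G'_x=\Phi_SG_x$, $p=\psi(G'_x)$ and $B_x=R_\cB G'_x$. Choose a stability condition in $\Sigma_\cB$ for which all $B_x$ are stable of phase $0$. Since $\ell_S(G_x)>0$, we can shift $S$ so that $\psi(G_x)-1<\psi(\partial S)<\psi(G_x)<p$. By Lemma \ref{adj} there are triangles
\[
S\otimes W_x\to N_x\to B_x,\qquad W_x=\Hom(\partial S,G_x)\ne0.
\]
As $\ell_\cB(G'_x)\ge1$, the triangle $\Phi_\cB G'_x[-1]\to\partial B_x\to G'_x$ shows that $G'_x$ is one of the two stable factors of $\partial B_x$. So the $B_x$ are not all isomorphic.

Let $E\in\cB$ be stable of phase $\ge0$. Then $\Hom^{<0}(E,B_x)=0$ for all $x$, so $\partial E>p-1$ by Lemma \ref{ell}(a). Also $\Hom(E,B_x)=0$ for some $x$, so $\partial E$ has no summand with phase in $(p-1,p)$. Thus $\partial E\ge p>\psi(\partial S)$, and $\Hom(E,S)=0$ by (\ref{les}).

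By Lemma \ref{eta}(a), giving $S$ the phase $t$ produces a path $\sigma_t$ in $\Sigma_\cB*\Sigma_S$ for $t$ near $0$. For $\sigma_0$ the objects $S$ and $B_x$ are stable of phase $0$. Since $S$ is a proper subobject of $N_x$ and $\Hom(N_x,N_x)=\CC$, we have $\Hom(N_x,S)=0$. So no proper subobject of $N_x$ in $\cP_0(0)$ maps onto $B_x$, and all proper subobjects are direct sums of copies of $S$. Hence all $N_x$ are $\sigma_t$-stable of the same phase for $t$ slightly negative.

\textbf{Case (b).} Put $G'_x=\Phi_\cA G_x$, $p=\psi(G'_x)$ and $A_x=R_\cA G_x$, and let all $A_x$ be stable of phase $0$. As before, they are not all isomorphic. Shift $S$ so that $p-1<\psi(\partial S)<p$. There are triangles
\[
A_x\to N_x\to S\otimes W_x,\qquad W_x=\Hom(\partial S,G'_x)\ne0.
\]
Let $E\in\cA$ be stable of phase $\le0$. By (\ref{two}), $\Hom^{\le0}(G'_x,\partial E)=0$ for all $x$ and $\Hom^1(G'_x,\partial E)=0$ for some $x$. So $\partial E\le p-1$ and $\Hom(S,E)=0$. Lemma \ref{eta}(b) gives a path $\sigma_t$ in $\Sigma_S*\Sigma_\cA$. Now $\Hom(S,N_x)=0$, so all proper quotients of $N_x$ in $\cP_0(0)$ are direct sums of copies of $S$. Hence all $N_x$ are $\sigma_t$-stable of the same phase for $t$ slightly positive.\hfill$\Box$

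This completes the proof of Theorem \ref{main}.

\subsection{The projective plane}

Li \cite{Li} proved that the geometric stability conditions on $\PP^2$, together with the algebraic ones constructed from exceptional triples, form a connected component of $\Stab(\PP^2)$, and that this component is contractible. Theorem \ref{main} therefore gives the following.

\begin{cor}\label{plane}
Every stability condition on $\PP^2$ is geometric or algebraic, and $\Stab(\PP^2)$ is contractible.
\end{cor}

\begin{rem}
For the other del Pezzo surfaces we prove connectedness only. Our argument does not decide whether their stability manifolds are contractible.
\end{rem}

\end{document}
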